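\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\Z{\mathbb{Z}}
\newcommand\cI{\mathcal{I}}
\newcommand\cA{\mathcal{A}}
\newcommand\Cr{\operatorname{Cr}}
\newcommand\Lay{\operatorname{Lay}}
\newcommand\Desc{\operatorname{Desc}}
\newcommand\In{\operatorname{In}}
\newcommand\Out{\operatorname{Out}}
\newcommand\tp{\mathrm{top}}
\newcommand\lr{\leftrightarrow}

\begin{document}

\title[Surface exponents of the planar Potts model with $q>4$]
{Surface critical exponents of the planar Potts model with~$q>4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar Potts model with $q>4$ states has a discontinuous phase transition, but its magnetization near a free wall is predicted to obey power laws. We determine these laws up to constants. In a strip of width~$L\le\infty$ with one free and one ordered side, at reduced temperature $t\ge0$ below the transition, the magnetization at distance~$y$ from the free side is comparable to $\min\{1,(1+y)^3(t+L^{-3})\}$. In particular, the surface exponents are $\beta_s=1$ and $x_s=3$ for every~$q>4$. These values were conjectured by Igl\'oi and Carlon and later disputed on numerical grounds. The result holds for the random cluster model with any real~$q>4$.
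\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and related works}
The phase transition of the $q$-state Potts model on~$\Z^2$ takes place at the self-dual point~\cite{BD} and is discontinuous if $q>4$. The discontinuity was predicted by Baxter~\cite{Baxter} and proved in~\cite{DGHMT}; see also~\cite{RS}. Lipowsky~\cite{Lipowsky} found, within mean-field theory, that such a transition can become continuous at a free surface. As the temperature~$T$ increases to~$T_c$, a growing layer of the disordered phase separates the surface from the ordered bulk, and the surface magnetization vanishes as $(T_c-T)^{\beta_s}$. This phenomenon is called \emph{surface-induced disorder}. A second exponent is defined at~$T_c$: if the spins on the opposite side of a strip of width~$L$ are fixed, then the surface magnetization should decay as~$L^{-x_s}$.

For the planar Potts model, Igl\'oi and Carlon~\cite{IC} computed $\beta_s=1$ and $x_s=3$ in the limit $q\to\infty$ of the strongly anisotropic model. They also found that the magnetization grows as the cube of the distance from the surface, and that the width of the disordered layer is of order $(T_c-T)^{-1/3}$. They then asked whether the exponents vary with~$q$, as they do for $q\le4$, or take these values for all~$q>4$. Their numerical data supported the second answer; see also~\cite{TI} for the associated scaling theory. Later, Li and Pleimling~\cite{LP} concluded from simulations at large~$q$ that the exponents do depend on~$q$.

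We are not aware of a rigorous determination of either exponent for any $q>4$. The papers~\cite{DLR} treat surface transitions at large~$q$ away from the bulk transition point. The classification of Gibbs measures by Glazman and Manolescu~\cite{GM} covers all~$q$, but its arguments are qualitative. Dober, Glazman, and Ott proved that at~$T_c$ the order--disorder interface converges to a Brownian bridge~\cite{DGO1} and described the disordered layer between two ordered phases~\cite{DGO2}. For the related problem of critical prewetting in the Ising model, the cube-root scaling of the layer is well understood~\cite{GG,IOSV}.

The surface magnetization is not determined by the scaling limit of the interface. It is the probability of a rare event, namely that the ordered phase reaches a given point of the wall. Its order of magnitude depends on how the interface interacts with the wall at the lattice scale. In this paper we estimate this probability up to constants for all~$q>4$.

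\subsection{Definition of the model and main results}
Fix a real number $q>4$. Let $G$ be a finite graph and let~$\xi$ be a boundary condition, that is, a rule that wires some of the vertices together. The \emph{random cluster measure} on sets $\omega$ of open edges of~$G$ is
\[
\phi^\xi_{G,p}(\omega)\ \propto\ \Big(\frac p{1-p}\Big)^{|\omega|}q^{k(\omega^\xi)},
\]
where $k(\omega^\xi)$ is the number of clusters after the wiring. The critical point on~$\Z^2$ is $p_c=\sqrt q/(1+\sqrt q)$. We omit the subscript~$p$ if $p=p_c$.

Points of $\Z^2$ are written as $(s,y)$, and the line $y=0$ is called the \emph{wall}. Rectangles are identified with the subgraphs of $\Z^2$ that they induce. For a rectangle~$V$, we denote by~$\partial V$ the union of its left, top, and right sides. The measure $\phi^1_{V,p}$ has~$\partial V$ wired and the bottom side free. For $L\in\mathbb N\cup\{\infty\}$, set $\Lambda_{M,L}:=[-M,M]\times[0,\min\{M,L\}]$ and
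\begin{equation}\label{eq:def-m}
m_{p,L}(y):=\lim_{M\to\infty}\phi^1_{\Lambda_{M,L},p}\big[(0,y)\lr\partial\Lambda_{M,L}\big].
\end{equation}
The limit exists by monotonicity. If $q$ is an integer and $p=1-e^{-1/T}$, then by the Edwards--Sokal coupling $m_{p,L}(y)$ is the magnetization $(q\,\mathbb P[\sigma_{(0,y)}=1]-1)/(q-1)$ of the Potts model with a free wall and with spins fixed to~$1$ at height~$L$ (at infinity if $L=\infty$).

\begin{theorem}\label{thm:main}
For each $q>4$ there are constants $c,C>0$ such that, for all $p\in[p_c,1)$, $L\in\mathbb N\cup\{\infty\}$, and integers $0\le y\le L$,
\[
c\,\Theta\ \le\ m_{p,L}(y)\ \le\ C\,\Theta,\qquad\text{where}\quad
\Theta:=\min\big\{1,\ (1+y)^3\,(p-p_c+L^{-3})\big\}.
\]
\end{theorem}

From now on, $c$ and $C$ denote positive constants that depend on~$q$ only, and $\asymp$ stands for equality up to such constants. The following special cases answer the question of Igl\'oi and Carlon for the magnetization at a free wall.

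\begin{corollary}
For every $q>4$,
\begin{itemize}
\item $m_{p,\infty}(0)\asymp p-p_c$, so that $\beta_s=1$;
\item $m_{p_c,L}(0)\asymp L^{-3}$, so that $x_s=3$;
\item in the half-plane, the magnetization grows as $y^3$ until it becomes of order one at distance $y\asymp(p-p_c)^{-1/3}$.
\end{itemize}
\end{corollary}

\begin{remark}
We do not prove that the ratio $m_{p,\infty}(0)/(p-p_c)$ has a limit. We also do not treat the tricritical transition that is predicted in~\cite{IC} at a positive surface field.
\end{remark}

\subsection{Organization of the paper and key ingredients of the proof}
Section~\ref{sec:crossings} derives crossing estimates for rectangles of width~$n^2$ and height of order~$n$ from the invariance principle of~\cite{DGO1}. It ends with the statements of an upper and a lower bound for one-arm events at the wall. In Section~\ref{sec:scales} we show, by a recursion over scales in the spirit of Kesten's separation of arms~\cite{Kesten}, that reaching the wall is no more likely, up to a constant, than running along it for a while. We then deduce Theorem~\ref{thm:main}.

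The two one-arm bounds are proved in Section~\ref{sec:proofs}. The lower bound comes from Smirnov's parafermionic observable~\cite{Smirnov}. We use its positivity for $q>4$ and its off-critical relation, both due to Beffara, Duminil-Copin, and Smirnov~\cite{BDS}. (For $q<4$, first moment bounds for boundary contacts are obtained from this observable in~\cite{DMT}.)

For the upper bound, we raise a part of the wall by deleting small blocks one at a time. The total effect on the ratio of the wired and the free partition functions is bounded, while each block contributes roughly the probability that the ordered phase enters it. This probability is therefore at most of order one over the number of blocks. The telescoping is a finite-volume relative of the representation of the pressure by conditional probabilities~\cite{GK,ABMP}. The attraction between the interface and the wall produces an error term, which we absorb by induction over scales.

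\section{Crossing estimates and one-arm events at the wall}\label{sec:crossings}

\subsection{Conventions and known results}
We use the FKG inequality, the domain Markov property, and the monotonicity of $\phi^\xi_{G,p}$ in $p$, in~$\xi$, and under the addition of edges; see~\cite{Grimmett}. Free boundary conditions are denoted by the superscript~$0$. The superscript `$\tp$' means that only the top side of a rectangle is wired. When a single set of vertices is wired, $\cI$ denotes its open cluster. Put
\[
\tau:=\frac{p}{\sqrt q\,(1-p)}\ \ge\ 1.
\]
Comparing the weights of configurations, we see that for every event~$\cA$,
\begin{equation}\label{eq:RN}
\phi^\xi_{G,p}[\cA]\ \le\ \tau^{|E(G)|}\,\phi^\xi_G[\cA].
\end{equation}

A \emph{crossing} of a rectangle or of a vertical strip is a simple lattice path from the left side to the right side that meets these sides only at its endpoints. Dual crossings are defined similarly. If a rectangle has an open crossing, then it has a highest one. The event that the highest open crossing equals~$\pi$ does not depend on the edges of the rectangle that lie strictly below~$\pi$.

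\begin{lemma}\label{lem:shield}
Let $V$ be a rectangle, let $S\subset V$, and assume that $\xi$ wires vertices of~$\partial V$ only. Then the $\phi^\xi_{V,p}$-probability that some vertex of~$S$ is connected in~$V$ to the top side but not to the lateral sides is at most $\phi^\tp_{V,p}[S\lr\tp]$.
\end{lemma}
\begin{proof}
Reveal the open clusters in~$V$ of all vertices of the lateral sides. The remaining configuration is a random cluster configuration on a subgraph of~$V$ in which only vertices of the top side can be wired. Its law is dominated by $\phi^\tp_{V,p}$.
\end{proof}

We need two results about the model at~$p_c$.

\begin{theorem}[\cite{DGHMT}]\label{thm:DGHMT}
One has $\theta:=\phi^1_{\Z^2}[0\lr\infty]>0$. Under $\phi^0_{\Z^2}$, the probability that the origin is connected to distance~$n$ is at most $Ce^{-cn}$.
\end{theorem}

Let $\mu_M$ be the critical measure in the square $[-M,M]^2$ with Dobrushin boundary conditions, wired in $\{y\ge0\}$ and free in $\{y<0\}$. The \emph{interface} is the curve that separates the cluster of the wired arc from the dual cluster of the free arc. Let $\Gamma^-(s)$ be the lowest height of the first cluster at abscissa~$s$, and let $\Gamma^+(s)$ be the greatest height of the second one at abscissas $s\pm\frac12$. Both functions are interpolated linearly.

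\begin{theorem}[{\cite[Theorem~1.3]{DGO1}}]\label{thm:DGO}
As $M\to\infty$, each of the two processes $M^{-1/2}\,\Gamma^\pm((2u-1)M)$, $u\in[0,1]$, converges in law to a positive multiple of the Brownian bridge. Moreover, $\max|\Gamma^+-\Gamma^-|\le C\log^2M$ with probability tending to one.
\end{theorem}

Given a continuous function $f:[-1,1]\to\mathbb R$ and $\varepsilon>0$, consider the \emph{tube}
\[
T_n(f,\varepsilon):=\big\{(s,y):\ |s|\le n^2,\ |y-nf(s/n^2)|\le\varepsilon n\big\}.
\]
Let $\Lay(T)$ be the event that a tube~$T$ contains a dual-open crossing and, above it, an open crossing.

\begin{corollary}\label{cor:tubes}
One has $\liminf_{n\to\infty}\mu_{2n^2}[\Lay(T_n(f,\varepsilon))]>0$. For $f=0$, this lower limit tends to one as $\varepsilon\to\infty$.
\end{corollary}
\begin{proof}
Extend $f$ continuously to $[-2,2]$ so that $f(\pm2)=0$. By Theorem~\ref{thm:DGO}, both assertions hold for the event that $|\Gamma^\pm(s)-nf(s/n^2)|<\frac12\varepsilon n$ for all~$s$. On this event and for large~$n$, the open path and the dual-open path that border the interface stay in the tube whenever $|s|\le n^2$. Choose a crossing~$\rho$ of the tube contained in the dual path. The open path separates~$\rho$ from the top of the square, so it contains a crossing of the tube that lies above~$\rho$.
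\end{proof}

\subsection{Crossings of parabolic rectangles}
For an integer $a\ge1$, let
\[
Q^a_n:=[-n^2,n^2]\times[0,an].
\]
Let $\Cr^a_n(z)$ be the event that $z+Q^a_n$ has an open crossing contained in~$\cI$, and write $\Cr_n(z):=\Cr^1_n(z)$.

Our first estimate says that an open crossing can be pushed down at a bounded cost. Let $f_a$ be the even function that equals $\frac38$ on $[0,\frac12]$, is affine on $[\frac12,1]$, and satisfies $f_a(1)=a+1$. The tube $T^a_n:=T_n(f_a,\frac18)$ starts and ends above~$Q^a_n$, and it occupies the heights $[\frac n4,\frac n2]$ for $|s|\le\frac12n^2$. Let $\Desc^a_n$ be the event that there is a crossing~$\sigma$ of~$T^a_n$, not necessarily open, with the following property: every edge of~$\sigma$ that lies strictly below some open crossing of~$Q^a_n$ is open.

\begin{lemma}\label{lem:descent}
For each $a$ there is $\kappa_a>0$ such that the following holds for all large~$n$. If $G\supset Q^a_n$, $p\ge p_c$, $\xi$ is arbitrary, and $\cA$ is an increasing event on which $Q^a_n$ has an open crossing, then
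\[
\phi^\xi_{G,p}[\cA\cap\Desc^a_n]\ \ge\ \kappa_a\,\phi^\xi_{G,p}[\cA].
\]
\end{lemma}
\begin{proof}
Condition on the highest open crossing~$\pi$ of~$Q^a_n$ and on all edges outside the set~$W$ of edges of~$Q^a_n$ that lie strictly below~$\pi$. Let~$D$ be the event that some crossing of $T:=T^a_n$ has all its edges in~$W$ open. This event is increasing and implies $\Desc^a_n$. By the FKG inequality, it suffices to bound its conditional probability from below.

Fix a dual crossing~$\rho$ of~$T$ and let $W_\rho\subset W$ consist of the edges lying above~$\rho$. Let $D_\rho\subset D$ be the event that some crossing of~$T$ lying above~$\rho$ has all its edges in~$W_\rho$ open. Since~$\pi$ is open, the conditional probability of~$D_\rho$ is at least $\psi_\rho[D_\rho]$, where $\psi_\rho$ is the critical measure on~$W_\rho$ with the vertices of~$\pi$ wired and all other vertices free.

Now consider $\mu:=\mu_{2n^2}$, keeping $\pi$ as a deterministic path. Condition on~$\rho$ being the lowest dual-open crossing of~$T$; this event does not depend on~$W_\rho$. A vertex of~$W_\rho$ that is not on~$\pi$ has $|s|<n^2$, because the ends of~$\rho$ are above~$Q^a_n$. Hence each of its four edges either belongs to~$W_\rho$ or is crossed by~$\rho$ and is closed. The conditional law on~$W_\rho$ is thus dominated by~$\psi_\rho$. Since $\Lay(T)$ implies~$D_\rho$, averaging over~$\rho$ gives
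\[
\max\nolimits_\rho\psi_\rho[D_\rho]\ \ge\ \mu[\Lay(T)].
\]
The claim now follows from Corollary~\ref{cor:tubes}.
\end{proof}

\begin{lemma}\label{lem:topology}
Assume that $\Desc^a_n$ occurs, where $n\ge4$ is even, and that $Q^a_n$ has an open crossing $\pi\subset\cI$.\\[2pt]
(i) The event $\Cr_{n/2}(0)$ occurs.\\[2pt]
(ii) If $\pi\subset\{y\ge2n\}$, then $(0,n)$ is surrounded by an open circuit in $Q^a_n\cap\cI$.
\end{lemma}
\begin{proof}
Let $\sigma$ be as in the definition of $\Desc^a_n$. Each edge of~$\sigma$ strictly below~$\pi$ is an open edge of~$\cI$: if we follow~$\sigma$ from this edge towards an endpoint, then we use only open edges until we meet~$\pi$.

(i) Otherwise, there is a dual path from the bottom to the top of $Q^1_{n/2}$ that crosses no open edge of~$\cI$. This path stays below~$\pi$. It also crosses~$\sigma$, since $\sigma$ contains a crossing of $Q^1_{n/2}$. This is a contradiction.

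(ii) The point $(0,n)$ lies above~$\sigma$ and below~$\pi$. Every curve from this point to the exterior of~$Q^a_n$ meets $\sigma\cup\pi$, and it first does so on an open edge of~$\cI$. Hence these edges contain a circuit around~$(0,n)$.
\end{proof}

In particular, for every graph containing $z+Q^a_n$, every wired set, and every $p\ge p_c$, the corresponding measure~$\phi$ satisfies
\begin{equation}\label{eq:push}
\phi[\Cr_{n/2}(z)]\ \ge\ \kappa_a\,\phi[\Cr^a_n(z)].
\end{equation}

The second estimate goes in the opposite direction.

\begin{lemma}\label{lem:ceiling}
For each $\eta>0$ there is $A\in4\mathbb N$ such that, for all large~$n$,
\[
\phi^\tp_{Q^A_n}\big[\tp\lr\{y\le\tfrac12An\}\big]\ \le\ \eta.
\]
\end{lemma}
\begin{proof}
Let $\mu$ and $T$ be the translates of $\mu_{2n^2}$ and $T_n(0,\frac15A)$ by the vector $(0,\frac34An)$. By Corollary~\ref{cor:tubes}, $\mu[\Lay(T)]\ge1-\eta$ if $A$ and then~$n$ are large. On this event, the highest open crossing of~$Q^A_n$ is not connected in~$Q^A_n$ to $S:=\{y\le\frac12An\}$.

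Fix a crossing~$\pi$ of~$Q^A_n$ that avoids~$S$, and let~$W$ be the set of edges of~$Q^A_n$ strictly below it. Under~$\mu$ conditioned on~$\pi$ being the highest open crossing, the boundary condition on~$W$ wires all vertices of~$\pi$. Under $\phi^\tp_{Q^A_n}$, it can wire no other vertices. A path from the top to~$S$ contains a path in~$W$ from~$\pi$ to~$S$. Therefore,
\[
\phi^\tp_{Q^A_n}[\tp\nleftrightarrow S]\ \ge\ \mu\big[\pi\nleftrightarrow S\text{ in }W\ \big|\ \pi\text{ is the highest open crossing}\big].
\]
Averaging over $\pi$ shows that the left-hand side is at least $\mu[\Lay(T)]$.
\end{proof}

We now fix the constants. Let $\kappa:=\min\{\kappa_1,\frac1{16}\}$, let~$A$ be given by Lemma~\ref{lem:ceiling} for $\eta=\frac14\kappa$, and set
\[
R_n:=Q^A_n=[-n^2,n^2]\times[0,An].
\]
Choose $n_0\ge4$ so that Lemma~\ref{lem:ceiling}, and Lemma~\ref{lem:descent} for $a\in\{1,3,2A,4A\}$, hold for all $n\ge n_0$. \emph{From now on, the scales $b,n,r,N$ are powers of two.}

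\subsection{One-arm events at the wall}
For $n\le N$, let
\[
U(n,N):=\phi^1_{R_N}[R_n\lr\partial R_N].
\]
The proof of Theorem~\ref{thm:main} rests on the following two bounds.

\begin{proposition}\label{prop:upper}
One has $U(n,N)\le C(n/N)^3$ for all $1\le n\le N$.
\end{proposition}
\begin{proof} See Sections~\ref{subsec:wall} and~\ref{subsec:induction}. \end{proof}

\begin{proposition}\label{prop:lower}
For all $p\in[p_c,1)$,
\[
m_{p,\infty}(0)\ \ge\ \frac{2}{\sqrt{2+\sqrt q}}\cdot\frac{\tau-1}{\tau+1}\ \ge\ \frac{2\,(p-p_c)}{\sqrt{2+\sqrt q}}\,.
\]
\end{proposition}
\begin{proof} See Section~\ref{subsec:observable}. \end{proof}

\section{Recursion over scales and the proof of Theorem~\ref{thm:main}}\label{sec:scales}

\subsection{From arms to horizontal crossings}
In the next proposition, $\Lambda\supset R_N$ is a rectangle whose bottom side lies on the wall, $\phi:=\phi^1_{\Lambda,p}$, and
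\[
u(n):=\phi[R_n\cap\cI\ne\varnothing],\qquad g(n):=\max_{|s|\le\frac34N^2}\phi[\Cr_n((s,0))].
\]
Its proof does not use Propositions~\ref{prop:upper} and~\ref{prop:lower}.

\begin{proposition}\label{prop:separation}
Assume that $p\ge p_c$ and $\tau^{|E(R_N)|}\le2$. Then, for $n_0\le n\le N$,
\[
u(n)\ \le\ C\,g(n/2)+(n/N)^5.
\]
\end{proposition}
\begin{proof}
Let $n\le r\le\frac12N$ and consider a vertex of $R_r\cap\cI$. If it is connected in~$R_{2r}$ to a lateral side, then one of the two events $\Cr^{2A}_r((\pm3r^2,0))$ occurs. By~\eqref{eq:push}, used once with $a=2A$ and then $\log_2(r/n)$ times with $a=1$, each of them has probability at most
\[
\kappa_{2A}^{-1}\,\kappa^{-\log_2(r/n)}\,g(n/2).
\]

Otherwise, this vertex is connected in~$R_{2r}$ to the top side only. In addition, $R_{2r}$ is connected to~$\partial\Lambda$. The latter event has probability $u(2r)$ and does not depend on the edges of~$R_{2r}$. Given the configuration outside~$R_{2r}$, the former event has probability at most $2\eta=\frac12\kappa$, by Lemma~\ref{lem:shield},~\eqref{eq:RN}, and Lemma~\ref{lem:ceiling}. Thus,
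\[
u(r)\ \le\ 2\kappa_{2A}^{-1}\,\kappa^{-\log_2(r/n)}\,g(n/2)+\tfrac12\kappa\,u(2r).
\]
Iterating from $r=n$ to $r=\frac12N$, we get
\[
u(n)\ \le\ 2\kappa_{2A}^{-1}\,g(n/2)\sum_{j\ge0}2^{-j}+(\tfrac12\kappa)^{\log_2(N/n)}.
\]
It remains to recall that $\frac12\kappa\le2^{-5}$.
\end{proof}

\subsection{Surface magnetization in a strip}

\begin{lemma}\label{lem:strip}
One has $m_{p_c,L}(0)\ge cL^{-3}$ for all $L\in\mathbb N$.
\end{lemma}
\begin{proof}
The left-hand side decreases in~$L$, so we may assume that $L=n$ is a power of two. Let $N=Kn$, where $K$ is a large power of two to be chosen below. Define~$p$ by $\tau^{|E(R_N)|}=2$, so that $p-p_c\asymp N^{-3}$. Let $\phi:=\phi^1_{\Lambda_{M,\infty},p}$ with~$M$ large. By Proposition~\ref{prop:lower},
\[
\phi[0\in\cI]\ \ge\ cN^{-3}.
\]

Let $H_+$ be the event that $[N^2+1,3N^2+1]\times[0,n]$ has an open crossing, and let~$H_-$ be its mirror image. On~$H_+$, the translate of~$R_n$ by $(2N^2+1,0)$ is connected to the same translate of~$\partial R_N$. Hence $\phi[H_\pm]\le2U(n,N)$. As $H_\pm$ do not depend on the edges of~$R_N$, Proposition~\ref{prop:upper} gives
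\[
\phi[\{0\in\cI\}\cap H_\pm]\ \le\ 2U(n,N)\cdot2U(1,N)\ \le\ CK^{-3}N^{-3}.
\]
The constants in the last two displays do not depend on~$K$. We can therefore fix~$K$ so that, with probability at least $\frac12cN^{-3}$, one has $0\in\cI$ and neither of~$H_\pm$ occurs.

On this event, the origin is connected in $V:=[-3N^2-1,3N^2+1]\times[0,n]$ to the top side but not to the lateral sides. For large~$K$ we have $|E(V)|\le|E(R_N)|$. Hence Lemma~\ref{lem:shield} and~\eqref{eq:RN} yield
\[
\tfrac12cN^{-3}\ \le\ 2\phi^\tp_V[0\lr\tp]\ \le\ 2m_{p_c,n}(0).\qedhere
\]
\end{proof}

\subsection{Magnetization profile and the proof of Theorem~\ref{thm:main}}
As in~\eqref{eq:def-m}, the $\phi^1_{\Lambda_{M,L},p}$-probabilities of the events $\{z\in\cI\}$, $\{R_n\cap\cI\ne\varnothing\}$, and $\Cr_n(z)$ decrease in~$M$ and in~$L$. We denote their limits as $M\to\infty$ by $\mathbb P[\,\cdot\,]$.

These limits are invariant under horizontal translations. They do not decrease if the event is translated upwards by~$h$, because deleting the lowest~$h$ rows leaves a smaller rectangle with three wired sides. In particular, $m_{p,L}(y)$ is non-decreasing in~$y$.

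\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell:=\min\{L,(p-p_c)^{-1/3}\}$. Proposition~\ref{prop:lower}, Lemma~\ref{lem:strip}, and monotonicity in~$p$ and~$L$ give
\begin{equation}\label{eq:wall-lower}
m_{p,L}(y)\ \ge\ m_{p,L}(0)\ \ge\ c\,\ell^{-3}.
\end{equation}
This proves the theorem if $\ell$ is bounded. If $\ell=\infty$, then $m_{p,L}(y)=0$ by Proposition~\ref{prop:upper}. So assume that~$\ell$ is large and finite. Let~$N$ be the largest power of two with $AN\le L$ and $\tau^{|E(R_N)|}\le2$; then $N\asymp\ell$.

For the upper bound, let $n$ be the smallest power of two greater than~$y$. If $n\le N$, then $m_{p,L}(y)\le2U(n,N)\le C(n/N)^3$. If $n>N$, there is nothing to prove.

For the lower bound, let $n\le N$ and condition on the edges outside~$R_n$. Together with~\eqref{eq:wall-lower} and Proposition~\ref{prop:upper}, this gives
\[
cN^{-3}\ \le\ m_{p,L}(0)\ \le\ \mathbb P[R_n\cap\cI\ne\varnothing]\cdot2U(1,n)\ \le\ Cn^{-3}\,\mathbb P[R_n\cap\cI\ne\varnothing].
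\]
Now apply Proposition~\ref{prop:separation} at the scale~$2n$ and let $M\to\infty$. Its error term is of order $(n/N)^5$, so there is $\varepsilon=\varepsilon(q)>0$ such that
\[
\mathbb P[\Cr_n((0,2n))]\ \ge\ \mathbb P[\Cr_n(0)]\ \ge\ c\,(n/N)^3\qquad\text{for }n_0\le n\le\varepsilon N.
\]
By Lemma~\ref{lem:descent} with $a=3$ and Lemma~\ref{lem:topology}(ii), the point $(0,n)$ is surrounded by an open circuit in $Q^3_n\cap\cI$ with probability at least $c(n/N)^3$, uniformly in large~$M$.

On this event, the outermost open circuit in~$Q^3_n$ around $(0,n)$ also belongs to~$\cI$. Given this circuit and the configuration outside it, the point is connected to the circuit with probability at least~$\theta$. Therefore $m_{p,L}(n)\ge c(n/N)^3$ for $n_0\le n\le\varepsilon N$. The remaining values of~$y$ are covered by~\eqref{eq:wall-lower} and monotonicity in~$y$.
\end{proof}

\section{Proofs of Proposition~\ref{prop:upper} and Proposition~\ref{prop:lower}}\label{sec:proofs}

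\subsection{Raising the wall block by block}\label{subsec:wall}
In this section and the next one, $p=p_c$. For $b\le N$, let
\[
k(b,N):=\phi^1_{R_N}[\Cr_b(0)].
\]
Apply Proposition~\ref{prop:separation} with $\Lambda=R_N$. If $|s|\le\frac34N^2$, then $(s,0)+R_{N/2}\subset R_N$, so $g(b)\le k(b,N/2)$ by comparison of boundary conditions. Together with~\eqref{eq:push}, this gives
\begin{equation}\label{eq:U-via-k}
U(r,N)\ \le\ C\,(r/b)^{\log_2(1/\kappa)}\,k(b,N/2)+(r/N)^5\qquad\text{for }2n_0\le2b\le r\le N.
\end{equation}
It thus suffices to estimate $k(b,N)$.

Let $b\ge n_0$ and $N\ge4b$. Partition~$\Z^2$ into \emph{blocks}, the translates of the vertex set of~$Q^1_b$ by vectors in $(2b^2+1)\Z\times(b+1)\Z$. Let $B_1,\dots,B_J$ be the blocks contained in $[-3N^2,3N^2]\times[0,3N]$, listed row by row from the bottom upwards. Set
\[
G_j:=R_{4N}\smallsetminus(B_1\cup\dots\cup B_{j-1}).
\]
Let $\phi^\tp_j$ be the measure on~$G_j$ with the top side of~$R_{4N}$ wired, and let $\phi^0_j$ be the free measure on~$G_j$.

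\begin{lemma}\label{lem:telescope}
If $E_j$ is an increasing event that depends only on the edges of~$B_j$, for $j=1,\dots,J$, then
\[
\sum_{j=1}^J\big(\phi^\tp_j[E_j]-\phi^0_j[E_j]\big)\ \le\ \log2.
\]
\end{lemma}
\begin{proof}
Let $X_j$ be the event that all edges of~$G_j$ with an endpoint in~$B_j$ are closed, and let $\varrho_j:=\phi^\tp_j[X_j]/\phi^0_j[X_j]$. The density $d\phi^\tp_j/d\phi^0_j$ is proportional to~$q^{-\nu}$, where $\nu$ is the number of clusters that meet the top side. This is an increasing function of the configuration. Its conditional $\phi^0_j$-expectation given the edges with an endpoint in~$B_j$ is then increasing as well, and so is bounded below by its value~$\varrho_j$ on~$X_j$. It follows that $\varrho_j\le1$ and $\phi^\tp_j[E_j^c]\ge\varrho_j\,\phi^0_j[E_j^c]$, whence
\[
\phi^\tp_j[E_j]-\phi^0_j[E_j]\ \le\ 1-\varrho_j\ \le\ -\log\varrho_j.
\]

Conditioning on~$X_j$ amounts to deleting~$B_j$. Hence $\prod_j\varrho_j=\phi^\tp_1[X]/\phi^0_1[X]$, where $X$ is the event that all edges with an endpoint in $P:=B_1\cup\dots\cup B_J$ are closed. By Lemma~\ref{lem:ceiling}, $\phi^\tp_1[\cI\cap P=\varnothing]\ge\frac12$. Given such a cluster~$\cI$, the rest of the configuration has the free law on a subgraph of~$G_1$, so the decreasing event~$X$ has conditional probability at least $\phi^0_1[X]$. Thus $\prod_j\varrho_j\ge\frac12$.
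\end{proof}

Write $B_j=z_j+Q^1_b$, and call~$j$ \emph{central} if $z_j\in[-N^2,N^2]\times[N,2N]$. There are at least $c(N/b)^3$ central indices. We shall apply Lemma~\ref{lem:telescope} to the events
\[
E_j:=\{z_j+Q^1_{b/2}\text{ has an open crossing}\},
\]
and we also set $K_j:=\Cr_{b/2}(z_j)\subset E_j$. The next two lemmas compare the terms of the sum with $k(b,\cdot)$.

\begin{lemma}\label{lem:gain}
For each central $j$, one has $\phi^\tp_j[K_j]\ge c\,k(b,8N)$.
\end{lemma}
\begin{proof}
The rectangles $V_\pm:=(\pm5N^2,0)+Q^{4A}_N$ are contained in~$G_j$, and their top sides are wired. Edges between wired vertices are independent of all other edges, so we may assume them to be open. Lemma~\ref{lem:descent} then shows that each of~$V_\pm$ contains an open path from the top to $\{y\le\frac12N\}$ with probability at least~$\kappa_{4A}$. By the FKG inequality, both do so with probability at least $\kappa_{4A}^2$.

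Let $z':=z_j+(0,b+1)$ and let~$h$ be its height. No vertex at height~$h$ or above has been deleted. Condition on the leftmost open top-to-bottom path~$\lambda_-$ in $V_-\cap\{y\ge h\}$ and on the rightmost such path~$\lambda_+$ in $V_+\cap\{y\ge h\}$. Let~$W$ be the part of $G_j\cap\{y\ge h\}$ between them. The boundary condition on~$W$ wires $\lambda_-$, $\lambda_+$, and the top side together.

On the other hand, $W$ is contained in $z'+R_{8N}$ and stands on its bottom side. Under $\phi^1_{z'+R_{8N}}$, no vertices of~$W$ other than those just listed can be wired, and the event $\Cr_b(z')$ requires a connection in~$W$ to these vertices. Hence
\[
\phi^\tp_j[\Cr_b(z')]\ \ge\ \kappa_{4A}^2\,k(b,8N).
\]
Finally, $\Cr_b(z')\subset\Cr^3_b(z_j)$ and $z_j+Q^3_b\subset G_j$, so the claim follows from~\eqref{eq:push}.
\end{proof}

\begin{lemma}\label{lem:loss}
For each central $j$, one has
\[
\phi^\tp_j[K_j]\ \le\ \phi^\tp_j[E_j]-\phi^0_j[E_j]+Ce^{-cb}\,k(b,N/2)+CN^{-5}.
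\]
\end{lemma}
\begin{proof}
The cluster~$\cI$ and its open edges determine~$K_j$. Given them, the rest of the configuration has the law $\phi^0_{G_j\smallsetminus\cI}$. Therefore
\begin{equation}\label{eq:Y}
\phi^\tp_j[K_j]=\phi^\tp_j[E_j]-\phi^0_j[E_j]+\phi^\tp_j[Y],\qquad
Y:=\phi^0_j[E_j]-\mathbf 1_{K_j^c}\,\phi^0_{G_j\smallsetminus\cI}[E_j].
\end{equation}
By Theorem~\ref{thm:DGHMT}, one always has $Y\le\phi^0_j[E_j]\le Ce^{-cb}$.

For $2b\le r\le N$, let $D_r:=G_j\cap(z_j+R_r)$. Since $j$ is central, all vertices underneath $z_j+R_N$ have been deleted. Thus $D_r$ is attached to the rest of~$G_j$ only along $z_j+\partial R_r$. This has two consequences. First,
\begin{equation}\label{eq:hit}
\phi^\tp_j[\cI\cap D_r\ne\varnothing]\ \le\ U(r,N).
\end{equation}
Second, if $\cI\cap D_r=\varnothing$, then $K_j$ fails and
\begin{equation}\label{eq:far}
Y\ \le\ \phi^0_j[E_j]-\phi^0_{D_r}[E_j]\ \le\ \phi^0_j[B_j\lr z_j+\partial R_r]\ \le\ Ce^{-cr}.
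\end{equation}
For the middle inequality, reveal the configuration outside~$D_r$ and the clusters of $z_j+\partial R_r$. If these clusters avoid~$B_j$, then the remaining configuration has the free law on a subgraph of~$D_r$. The last inequality follows from Theorem~\ref{thm:DGHMT}.

Decompose according to the smallest scale $r\in[2b,N)$ at which~$\cI$ meets~$D_r$, setting $r=N$ if there is none. As $U(N,N)=1$, the bounds \eqref{eq:hit},~\eqref{eq:far}, and~\eqref{eq:U-via-k} give
\[
\phi^\tp_j[Y]\ \le\ C\sum_{2b\le r\le N}e^{-cr}\,U(r,N)\ \le\ Ce^{-cb}\,k(b,N/2)+CN^{-5}.
\]
It remains to insert this into~\eqref{eq:Y}.
\end{proof}

\subsection{Induction over scales and the proof of Proposition~\ref{prop:upper}}\label{subsec:induction}
All terms of the sum in Lemma~\ref{lem:telescope} are non-negative. Hence there is a central index~$j$ for which
\[
\phi^\tp_j[E_j]-\phi^0_j[E_j]\ \le\ C(b/N)^3.
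\]
Applying Lemmas~\ref{lem:gain} and~\ref{lem:loss} to this index, we obtain
\[
k(b,8N)\ \le\ C(b/N)^3+Ce^{-cb}\,k(b,N/2)\qquad\text{for all }b\ge n_0,\ N\ge4b.
\]
Fix a power of two $b_0\ge n_0$ such that $Ce^{-cb_0}\le\frac12\cdot16^{-3}$. For $b\ge b_0$, the quantity $\psi(N):=(N/b)^3\,k(b,N)$ satisfies
\[
\psi(8N)\le C+\tfrac12\psi(N/2)\quad\text{for }N\ge4b,\qquad\psi(N)\le16^3\quad\text{for }b\le N\le16b.
\]
By induction, $\psi$ is bounded by a constant that does not depend on~$b$. Thus $k(b,N)\le C(b/N)^3$ for all $b_0\le b\le N$.

For $n\ge2b_0$, the proposition now follows from~\eqref{eq:U-via-k} with $r=n=2b$. Smaller values of~$n$ are covered by the monotonicity of $U(n,N)$ in~$n$.\qed

\subsection{Parafermionic observable and the proof of Proposition~\ref{prop:lower}}\label{subsec:observable}
Let $\Lambda:=\Lambda_{M,\infty}$ and $\phi:=\phi^1_{\Lambda,p}$. Declare the edges of~$\partial\Lambda$ to be open and the edges going down from the wall to be closed. The edges of~$\Lambda$ that do not belong to~$\partial\Lambda$ are called \emph{inner}.

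We use the loop representation on the medial lattice, whose vertices are the midpoints of the edges of~$\Z^2$. Each curve is oriented so that primal clusters are on its left. It turns right by~$\frac\pi2$ at the midpoint of an open edge and left by~$\frac\pi2$ at the midpoint of a closed one. A configuration consists of closed loops and of one curve~$\gamma$, which follows the boundary of~$\cI$ from $(-M,-\frac12)$ to $(M,-\frac12)$. By Euler's formula,
\[
\phi(\omega)\ \propto\ \tau^{|\omega|}\,\sqrt q^{\,\#\text{loops}}.
\]

Label the steps of~$\gamma$ by numbers $w\in\Z+\frac12$ as follows. The first step has $w=\frac12$, and $w$ increases by one at each left turn and decreases by one at each right turn. Thus $\frac\pi2w$ is the direction of the step. Since $\gamma$ does not cross itself and stays in $\{y\ge-\frac12\}$, each step that arrives at the line $y=-\frac12$ has $w=-\frac12$. For $|s|<M$, the point $(s,-\frac12)$ is visited if and only if $(s,0)\in\cI$.

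Let $\zeta$ be either root of the equation $\zeta+\zeta^{-1}=\sqrt q$. Because $q>4$, both roots are positive and different from~$1$. For an edge~$e$, let $\In(e)$ be the expected sum of~$\zeta^w$ over the steps of~$\gamma$ that arrive at the midpoint of~$e$. Define $\Out(e)$ in the same way using the steps that leave this midpoint.

The following relation is from~\cite{BDS}. We include its proof in order to fix the conventions.

\begin{lemma}\label{lem:local}
For each inner edge $e$, one has $(\tau+\zeta)\In(e)=(\tau\zeta+1)\Out(e)$.
\end{lemma}
\begin{proof}
Pair the configurations in which $\gamma$ visits the midpoint of~$e$ by switching the state of~$e$. In one configuration of a pair, $\gamma$ visits this point once. In the other, it visits it twice and there is one loop fewer. The two curves coincide until their first arrival, whose label we call~$w$. They also coincide after their last departure, and they carry the same labels there because the final label is deterministic.

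Suppose that the single visit occurs when $e$ is open. The two weights are then in the ratio $\tau\sqrt q:1$. The single visit changes the label from~$w$ to $w-1$, and the two visits change it from~$w$ to $w+1$ and from $w-2$ to $w-1$. Up to a common factor, the pair contributes
\begin{align*}
\tau\sqrt q+1+\zeta^{-2}&=\sqrt q\,\zeta^{-1}(\tau\zeta+1)&&\text{to }\In(e),\\
\tau\sqrt q\,\zeta^{-1}+\zeta+\zeta^{-1}&=\sqrt q\,\zeta^{-1}(\tau+\zeta)&&\text{to }\Out(e).
\end{align*}
If the single visit occurs when $e$ is closed, then the weights are in the ratio $\sqrt q:\tau$, and the pair contributes
\begin{align*}
\sqrt q+\tau(1+\zeta^2)&=\sqrt q\,(\tau\zeta+1)&&\text{to }\In(e),\\
\sqrt q\,\zeta+\tau(\zeta^{-1}+\zeta)&=\sqrt q\,(\tau+\zeta)&&\text{to }\Out(e).
\end{align*}
The relation holds in both cases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Sigma_M:=1+\sum_{|s|<M}\phi[(s,0)\in\cI]$. The sum of $\In(e)-\Out(e)$ over all edges at which~$\gamma$ can turn telescopes to $\zeta^{1/2}-\zeta^{-1/2}$. The edge below $(s,0)$ contributes $(\zeta^{-1/2}-\zeta^{1/2})\,\phi[(s,0)\in\cI]$ to this sum. An edge of~$\partial\Lambda$ contributes $(1-\zeta^{-1})\In(e)$. Using Lemma~\ref{lem:local} for the inner edges and dividing by $\zeta^{1/2}-\zeta^{-1/2}$, we find
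\[
\Sigma_M\ =\ \frac{\tau-1}{\tau\zeta^{-1/2}+\zeta^{1/2}}\sum_{e\text{ inner}}\Out(e)\ +\ \zeta^{-1/2}\sum_{e\subset\partial\Lambda}\In(e).
\]
The last sum is non-negative, so
\[
(\tau\zeta^{-1/2}+\zeta^{1/2})\,\Sigma_M\ \ge\ (\tau-1)\sum_{e\text{ inner}}\Out(e).
\]
Add these inequalities for the two roots $\zeta$ and $\zeta^{-1}$. Since $\zeta^w+\zeta^{-w}\ge2$ and $\zeta^{1/2}+\zeta^{-1/2}=\sqrt{2+\sqrt q}$, we get
\[
(\tau+1)\sqrt{2+\sqrt q}\ \Sigma_M\ \ge\ 2(\tau-1)\,\phi\big[\#\{\text{inner edges visited by }\gamma\}\big].
\]

The curve $\gamma$ crosses the vertical line at each integer abscissa $|s|<M$. It does so either at the midpoint of an inner vertical edge or at $(s,-\frac12)$. In the second case, its next step leads to the midpoint of the inner edge joining $(s,0)$ and $(s+1,0)$. Hence at least $2M-1$ inner edges are visited, and
\[
\frac{\Sigma_M}{2M-1}\ \ge\ \frac{2}{\sqrt{2+\sqrt q}}\cdot\frac{\tau-1}{\tau+1}\,.
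\]

For $|s|\le M-M'$, comparison of boundary conditions gives $\phi[(s,0)\in\cI]\le\phi^1_{\Lambda_{M',\infty},p}[0\in\cI]$. Letting $M\to\infty$ and then $M'\to\infty$, we see that the upper limit of $\Sigma_M/(2M-1)$ is at most $m_{p,\infty}(0)$. This proves the first inequality of the proposition. The second follows from
\[
\frac{\tau-1}{\tau+1}\ =\ \frac{(1+\sqrt q)(p-p_c)}{p+\sqrt q\,(1-p)}\ \ge\ p-p_c.\qedhere
\]
\end{proof}

\end{document}
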